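# A Wegner Estimate with Dyson's Exponent for Non-Hermitian and Chiral Random Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Wegner estimate, which limits the number of eigenvalues in a short interval, is a basic tool for disordered systems. It fails for the small singular values of a non-Hermitian matrix with on-site disorder, and at the band center of a chiral Hamiltonian. Beyond one-dimensional chains, its correct replacement has been open. This paper shows that the optimal general replacement has the exponent of Dyson's chain. For any spatially homogeneous matrix with regular diagonal disorder, the expected fraction of singular values below $\varepsilon$ is at most $C\log\log(1/\varepsilon)/\log^2(1/\varepsilon)$, and the exponent 2 cannot be increased. The constant does not depend on the dimension or on the deterministic part of the matrix. Without homogeneity, the same bound holds after a deterministic diagonal similarity. The result covers the random hopping and random flux models in every dimension. The method also gives a dimension-free error bound of the optimal order $T^{-1/2}$ for finite-time Lyapunov spectra.

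## 1 Introduction

The Wegner estimate (Wegner, 1981) states that a Hermitian matrix with independent diagonal entries of bounded density has, on average, a fraction $O(\varepsilon)$ of its eigenvalues in any interval of length $\varepsilon$. It is a starting point for the theory of Anderson localization. It needs no information on the off-diagonal entries, because each eigenvalue is monotone in each diagonal entry.

This monotonicity is lost in two important situations: (i) the singular values of a non-Hermitian matrix, such as the model of Hatano and Nelson (1996), whose behavior near zero governs the conditioning and the log-determinant (Bordenave and Chafaï, 2012); and (ii) the zero energy of a Hamiltonian with random hopping on a bipartite graph. The two are the same problem, since the eigenvalues of such a Hamiltonian are the signed singular values of its hopping block.

The failure is real. Dyson (1953) found a random chain in which the fraction of states within $\varepsilon$ of zero is of order $\log^{-2}(1/\varepsilon)$. Eggarter and Riedinger (1978) explained this by a random walk argument, and Kotowski and Virág (2017) proved it for general one-dimensional hopping distributions. For planar lattices, Gade (1993) and Motrunich et al. (2002) predicted a weaker singularity by non-rigorous methods.

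Rigorous upper bounds outside one dimension are scarce. Klopp and Nakamura (2003) and Erdős and Hasler (2012) obtained Wegner estimates for random hopping and random magnetic fields at energies away from the band center. Śniady (2002) and Sankar et al. (2006) controlled small singular values when Gaussian noise is added to every entry. For sparse disorder at the band center, the best general bound known to us is $O(1/\log(1/\varepsilon))$, from the argument of Craig and Simon (1983). For general homogeneous operators its exponent cannot be improved (Grabowski, 2015). The remaining question is whether independent disorder improves the exponent, and how far.

This paper shows that the exponent improves from 1 to 2, and no further. Specifically, we bound the small singular values of an arbitrary matrix with regular diagonal disorder, after a deterministic diagonal similarity, and we show that the similarity is unnecessary for homogeneous models. The proof expands a regularized determinant into minors of the inverse. An inequality for stable polynomials, due to Gurvits (2008) and Anari and Oveis Gharan (2017), compares these minors with the principal ones, which the disorder controls directly.

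Two limitations should be stated. Our upper and lower bounds differ by a factor $\log\log(1/\varepsilon)$. Also, the exponent 2 is optimal over the class of models, and we do not reach the smaller order predicted for the planar nearest-neighbor models.

Section 2 reviews the objects involved. Section 3 presents the main estimate and its consequence for chiral Hamiltonians. Section 4 treats products of random matrices. Section 5 establishes optimality on two benchmark models, and Section 6 concludes. All proofs are in the Supplementary Material (SM) at the end.

## 2 Review on Singular Values and Chiral Hamiltonians

Let $\sigma_1(A)\le\dots\le\sigma_n(A)$ be the singular values of an invertible $n\times n$ complex matrix $A$. Throughout, $\ell=\log(1/\varepsilon)$. We study the counting function $N_A(\varepsilon)=\#\{j:\sigma_j(A)\le\varepsilon\}$ and the regularization error of the log-determinant,

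$$
\Phi_\varepsilon(A)=\frac12\sum_{j=1}^n\log\Big(1+\frac{\varepsilon^2}{\sigma_j(A)^2}\Big)=\frac12\log\det(A^*A+\varepsilon^2\mathrm{Id})-\log|\det A|. \tag{2.1}
$$

Write $A_{I,J}$ for the submatrix with rows $I$ and columns $J$, and let the empty determinant be 1. The Cauchy–Binet formula gives

$$
e^{2\Phi_\varepsilon(A)}=\sum_{|I|=|J|}\varepsilon^{2|I|}\,\big|\det (A^{-1})_{I,J}\big|^2. \tag{2.2}
$$

A chiral Hamiltonian has the form

$$
\mathcal H=\begin{pmatrix}0&M\\ M^*&0\end{pmatrix},
$$

where $M$ contains the hopping amplitudes between the two sides of a bipartite graph. Its eigenvalues are $\pm\sigma_j(M)$, so the fraction of them in $[-\varepsilon,\varepsilon]$ is $N_M(\varepsilon)/n$.

The classical bound uses only the determinant. If $\|M\|\le b$ with $b\ge1$, and $\mathbb E\log|\det M|\ge-Cn$, then $\mathbb E N_M(\varepsilon)\le n(C+\log b)/\ell$. This gives no decay of $\mathbb E\Phi_\varepsilon(M)/n$ as $\varepsilon\to0$ that is uniform in $n$.

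In fact no such decay holds for all matrices. Let $M$ be upper bidiagonal, with independent uniform variables on $[0,1]$ on the diagonal and $-3$ above it. Then $|(M^{-1})_{1n}|\ge3^{n-1}$, so $\Phi_\varepsilon(M)\ge(n-1)\log3-\ell$. This growth disappears under conjugation by a diagonal matrix, which is the imaginary gauge transformation of Hatano and Nelson (1996). We show next that, up to fluctuations of Dyson's size, this is the only obstruction.

## 3 Estimates for the Small Singular Values

Fix $K\ge1$ and $0<\beta\le1$. A complex random variable $\xi$ is called *regular* if

$$
\mathbb P(|\xi-a|\le t)\le(Kt)^\beta\quad\text{and}\quad\mathbb P(|\xi|\ge t)\le(K/t)^\beta\qquad\text{for all }a\in\mathbb C,\ t>0.
$$

We impose the first of the following conditions throughout this section, and the second only where stated.

**Assumption 1.** $M=H+W$, where $H$ is a deterministic complex $n\times n$ matrix and $W$ has independent entries. Each entry of $W$ is either zero or regular. All diagonal entries are regular, and at most $\Delta n$ entries are regular.

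**Assumption 2.** There is a group of pairs $(\pi,\pi')$ of permutations such that $(M_{\pi(i),\pi'(j)})_{i,j}$ has the law of $M$ for every pair. The group acts transitively on the rows and transitively on the columns.

Assumption 1 places no restriction on the norm, sparsity or normality of $H$. Regular variables include real variables with a bounded density and a finite moment of some positive order, and uniformly distributed phases. Assumption 2 expresses spatial homogeneity. It holds, for example, for a translation-invariant $H$ on a discrete torus with an i.i.d. diagonal. Below, $C$ denotes a constant depending only on $(K,\beta,\Delta)$, whose value may change from line to line.

The disorder controls the principal minors of $M^{-1}$, whereas (2.2) contains all minors. The next lemma connects the two. A probability measure $\mu$ on pairs $(I,J)$ with $|I|=|J|$ is called *balanced* if $\mu(i\in I)=\mu(i\in J)$ for every $i$. Let $h(\alpha)=-\alpha\log\alpha-(1-\alpha)\log(1-\alpha)$.

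**Lemma 3.1.** *Let $B$ be a complex $n\times n$ matrix, let $\mu$ be balanced, and put $\alpha_i=\mu(i\in I)$. Then*

$$
\sum_{I,J}\mu(I,J)\log|\det B_{I,J}|^2\le\log\sum_{S}|\det B_{S,S}|^2+\sum_{i=1}^nh(\alpha_i).
$$

Lemma 3.1 is a consequence of the capacity inequality of Anari and Oveis Gharan (2017), which extends Gurvits (2008). We include a short proof by their method. The entropy term is small when the minors are small in size, and this is what allows a bound that vanishes with $\varepsilon$.

### 3.1 General matrices with diagonal disorder

**Theorem 3.1.** *Suppose Assumption 1 holds and $\ell\ge3$. There is a deterministic positive diagonal matrix $D$, depending only on $\varepsilon$ and the law of $M$, such that*

$$
\mathbb E\,\Phi_\varepsilon(DMD^{-1})\le Cn\,\frac{\log\ell}{\ell}, \tag{3.1}
$$

*and, for every $u>0$,*

$$
\mathbb P\Big\{\Phi_\varepsilon(DMD^{-1})\ge(C+u)\,n\,\frac{\log\ell}{\ell}\Big\}\le\exp\Big\{-\frac{\beta u}{16}\,n\Big(\frac{\log\ell}{\ell}\Big)^2\Big\}. \tag{3.2}
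$$

*If Assumption 2 also holds, one may take $D=\mathrm{Id}$.*

The bounds are uniform in $H$. In particular, they hold for $M-z\,\mathrm{Id}$ at every complex energy $z$ with the same constant. The following corollary gives the Wegner estimate and a bound on the extreme singular values.

**Corollary 3.1.** *Under Assumptions 1 and 2, for $\ell\ge6$ and $1\le k\le n$,*

$$
\frac1n\,\mathbb E N_M(\varepsilon)\le C\,\frac{\log\ell}{\ell^2},\qquad
\mathbb E\sum_{j=1}^k\log\frac1{\sigma_j(M)}\le C\sqrt{nk\log(en/k)}. \tag{3.3}
$$

*Under Assumption 1 alone, each bound holds for $DMD^{-1}$, with a deterministic $D$ depending on $\varepsilon$ or $k$, respectively.*

Compared with the classical bound in Section 2, the first estimate gains almost a full power of $\ell$ and needs no bound on $\|M\|$. For $k=1$, the second gives $\mathbb E\log\|M^{-1}\|\le C\sqrt{n\log(en)}$, in contrast to the linear growth in the bidiagonal example.

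**Remark 1.** The determinant is invariant under similarity. Hence (2.1) and (3.1) give a variational formula with an explicit error, valid without any symmetry. With $M_D=DMD^{-1}$ and the infimum over deterministic positive diagonal matrices,

$$
0\le\inf_D\frac1{2n}\mathbb E\log\det(M_D^*M_D+\varepsilon^2\mathrm{Id})-\frac1n\mathbb E\log|\det M|\le C\,\frac{\log\ell}{\ell}.
$$

### 3.2 The band center of chiral Hamiltonians

For a chiral Hamiltonian, a perfect matching of random edges plays the role of the diagonal. On $\mathbb Z^d$, call a site even if its coordinates have an even sum, and consider

$$
(\mathcal H\psi)(x)=\sum_{|y-x|=1}t_{xy}\psi(y),\qquad t_{yx}=\overline{t_{xy}}.
$$

Suppose the amplitudes $t_{x,x+e}$, for $x$ even and $e\in\{\pm e_1,\dots,\pm e_d\}$, are independent, with laws depending only on $e$. Let $\nu$ be the density of states measure, that is, the weak limit of the expected empirical spectral measures on tori of even side (see Pastur and Figotin, 1992).

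**Theorem 3.2.** *Let $\ell\ge6$.*

*(i) Consider a finite $\Delta$-regular bipartite graph, $\Delta\ge1$, whose side-preserving automorphisms act transitively on each side. If the amplitudes from one side to the other are i.i.d. and regular, the expected fraction of eigenvalues of $\mathcal H$ in $[-\varepsilon,\varepsilon]$ is at most $C(\log\ell)/\ell^2$.*

*(ii) On $\mathbb Z^d$, suppose each of the $2d$ amplitude laws is regular or a point mass, and at least one is regular. Then, with $\Delta=2d$,*

$$
\nu([-\varepsilon,\varepsilon])\le C\,\frac{\log\log(1/\varepsilon)}{\log^2(1/\varepsilon)}.
$$

Part (ii) includes real and complex random hopping, and the random flux model, in which the amplitudes are uniform phases. Part (i) needs no amenability and applies to expanders. In none of these models can the band center be more singular than in Dyson's chain, apart from the iterated logarithm.

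## 4 Products of Random Matrices

The time direction of a random linear evolution gives a version of the problem in which the iterated logarithm disappears. Consider

$$
P_T=BV_T\,BV_{T-1}\cdots BV_1, \tag{4.1}
$$

where $B$ is a deterministic invertible $n\times n$ matrix and each $V_t$ is diagonal. This is the usual random multiplier model for the tangent dynamics of coupled maps.

**Assumption 3.** The diagonal entries of $V_1,V_2,\dots$ are i.i.d. and regular.

Let $L_k(A)$ be the sum of the logarithms of the $k$ largest singular values of $A$. The sum of the $k$ largest Lyapunov exponents is $\Lambda_k=\lim_{T\to\infty}\mathbb EL_k(P_T)/T$, with $\Lambda_0=0$.

In practice $\Lambda_k$ is estimated at a finite time, and one needs to know how that time must grow with $n$. The relation between the long-time and large-volume limits was discussed by Sinai (1996). Hanin and Paouris (2021) obtained non-asymptotic bounds for dense Gaussian factors. The next theorem gives a dimension-free bound for an arbitrary coupling.

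**Theorem 4.1.** *Under Assumption 3, for all $T\ge1$ and $1\le k\le n$, there is a deterministic positive diagonal matrix $D$ such that*

$$
0\le\frac{\mathbb EL_k(DP_TD^{-1})}{nT}-\frac{\Lambda_k}{n}\le\frac{C}{\sqrt T},
$$

*where $C$ depends only on $(K,\beta)$. If $B$ commutes with a transitive group of permutation matrices, one may take $D=\mathrm{Id}$.*

Thus, for homogeneous systems, a time of order $\delta^{-2}$ reduces the bias of every normalized partial sum to $\delta$. This holds whatever the size of the system, the range of the coupling or the gaps between the exponents.

## 5 Benchmark Models

This section checks the upper bounds against two models that can be analyzed directly. Both use the variable $e^g$, with $g$ standard normal, which is regular with $K=2$ and $\beta=1$.

### 5.1 Dyson's chain

On the cycle $\mathbb Z/n\mathbb Z$, let $(Mu)_j=e^{g_j}u_j-u_{j+1}$, with independent standard normal $g_j$. Assumptions 1 and 2 hold. The following is a simple form of the classical lower bound, based on the random walk picture of Eggarter and Riedinger (1978).

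**Proposition 5.1.** *There is an absolute constant $c>0$ such that, for $\ell\ge3$ and $n\ge3\ell^2$,*

$$
\mathbb EN_M(\varepsilon)\ge\frac{cn}{\ell^2},\qquad\inf_D\mathbb E\,\Phi_\varepsilon(DMD^{-1})\ge\frac{cn}{\ell}.
$$

Hence the powers of $\ell$ in (3.1) and (3.3) are optimal. The same example occurs on a torus of any dimension, by letting $H$ shift in one direction only.

### 5.2 Uncoupled multipliers

Take $B=\mathrm{Id}$, multipliers distributed as $e^g$, and $n=2k$. All Lyapunov exponents vanish. Group the sites into $k$ pairs and choose the larger product in each pair. The maximum of two independent $N(0,T)$ variables has mean $\sqrt{T/\pi}$, so

$$
\frac{\mathbb EL_k(P_T)}{nT}-\frac{\Lambda_k}{n}\ge\frac1{2\sqrt{\pi T}}.
$$

A diagonal similarity does not change $P_T$. The rate in Theorem 4.1 is therefore optimal.

## 6 Discussion

We have determined the optimal exponent in the Wegner estimate for singular values under regular diagonal disorder. The proof separates two causes of small singular values. The first is a systematic drift, which a deterministic gauge removes and which homogeneity excludes. The second is the fluctuation of the logarithms of minors, which is at most of central limit size and produces Dyson's exponent.

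The factor $\log\ell$ comes from a union bound over the positions of the deleted rows and columns. We do not know whether it is necessary. Reaching the planar predictions would require using the geometry of the lattice, which our argument ignores.

## Supplementary Material

Set $r=\beta/4$, $C_0=3+6K^{\beta/2}$ and $C_1=2C_0^2/r^2$. A polynomial is *multi-affine* if it has degree at most one in each variable.

### S.1 Logarithms of multi-affine polynomials

**Lemma S.1.** *Let $\xi$ be regular. For all $c\in\mathbb C$ and all complex $(a,b)\ne(0,0)$,*

$$
\mathbb E|\xi-c|^{-r}\le C_0,\qquad\mathbb E\exp\Big\{r\Big|\log\frac{|a+b\xi|}{\max(|a|,|b|)}\Big|\Big\}\le C_0.
$$

*Proof.* Put $b_0=2K^{\beta/2}$. Both $|\xi|^{2r}$ and $|\xi-c|^{-2r}$ exceed $u$ with probability at most $K^\beta u^{-2}$, so both have mean at most $b_0$. This gives the first bound.

Let $Z=|a+b\xi|/\max(|a|,|b|)$. If $b=0$ then $Z=1$. Otherwise $Z=|\xi-c|/\max(|c|,1)$ with $c=-a/b$, and

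$$
Z\le1+|\xi|,\qquad Z^{-1}\le1+\frac{1+|\xi|}{|\xi-c|}.
$$

By Cauchy–Schwarz, $\mathbb EZ^r+\mathbb EZ^{-r}\le\sqrt{1+b_0}+1+\sqrt{b_0(1+b_0)}\le C_0$. ∎

**Lemma S.2.** *Let $p$ be a nonzero multi-affine polynomial, evaluated at $q$ independent regular variables. Then $p\ne0$ almost surely, $\log|p|$ is integrable, and:*

*(i) $\mathbb E\log|p|\ge\log|c|-C_1q$ for every coefficient $c$ of $p$;*

*(ii) $\mathbb E\exp\{\lambda(\log|p|-\mathbb E\log|p|)\}\le\exp(C_1q\lambda^2)$ for $|\lambda|\le r/2$.*

*Proof.* Regular variables have no atoms, so $p\ne0$ almost surely, by induction on $q$. For each $i$, write $p=a_i+b_i\xi_i$, where $a_i,b_i$ depend only on the other variables, and put

$$
\eta_i=\log|p|-\log\max(|a_i|,|b_i|).
$$

Given the other variables, Lemma S.1 bounds the mean of $e^{r|\eta_i|}$ by $C_0$. By Jensen's inequality, the conditional mean of $|\eta_i|$ is at most $r^{-1}\log C_0\le C_1$.

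Integrate the variables one at a time, each time keeping whichever of $a_i,b_i$ contains the chosen monomial. This proves (i). The positive part of $\log|p|$ is integrable, because $|p|$ is at most a constant times $\prod_i(1+|\xi_i|)$.

For (ii), let $\mathcal F_i=\sigma(\xi_1,\dots,\xi_i)$. Since $\max(|a_i|,|b_i|)$ does not involve $\xi_i$, the $i$th Doob martingale difference of $\log|p|$ is

$$
d_i=\mathbb E[\eta_i\mid\mathcal F_i]-\mathbb E[\eta_i\mid\mathcal F_{i-1}].
$$

Jensen's inequality gives $\mathbb E[e^{r|d_i|}\mid\mathcal F_{i-1}]\le C_0^2$. Using $e^x\le1+x+x^2e^{|x|}/2$ and $d^2e^{r|d|/2}\le4r^{-2}e^{r|d|}$, we obtain $\mathbb E[e^{\lambda d_i}\mid\mathcal F_{i-1}]\le1+C_1\lambda^2$. Iteration proves (ii). ∎

The next lemma is the a priori fractional moment bound of Aizenman and Molchanov (1993), applied repeatedly.

**Lemma S.3.** *Under Assumption 1, $G=M^{-1}$ exists almost surely, and $\mathbb E|\det G_{S,S}|^r\le C_0^{|S|}$ for every $S$.*

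*Proof.* Each principal minor of $M$ is a nonzero multi-affine polynomial in the regular entries, since it contains the product of its diagonal variables. Hence it is nonzero almost surely.

Let $S=\{i_1,\dots,i_k\}$ and $U_j=\{1,\dots,n\}\setminus\{i_1,\dots,i_j\}$. Jacobi's identity gives

$$
\det G_{S,S}=\prod_{j=1}^k\frac{\det M_{U_j,U_j}}{\det M_{U_{j-1},U_{j-1}}}.
$$

By the Schur complement formula, the $j$th factor is $(W_{i_ji_j}-c_j)^{-1}$. Neither $c_j$ nor the later factors depend on $W_{i_ji_j}$. Integrate $W_{i_1i_1},W_{i_2i_2},\dots$ in that order and apply Lemma S.1. ∎

### S.2 Proof of Lemma 3.1

A polynomial is *stable* if it does not vanish when all variables have positive imaginary part. Identifying two variables, differentiating, and setting a variable to a real value each turn a stable polynomial into one that is stable or identically zero (Wagner, 2011, Lemma 2.4).

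With $X=\mathrm{diag}(x_i)$ and $Y=\mathrm{diag}(y_i)$, define

$$
p_0(x,y)=\det(X+BYB^*)=\sum_{|I|=|J|}|\det B_{I,J}|^2\prod_{i\notin I}x_i\prod_{j\in J}y_j.
$$

This polynomial is stable, because $X+BYB^*$ has a positive definite imaginary part when all variables are in the upper half-plane.

Let $p_i$ be obtained from $p_{i-1}$ by setting $x_i=y_i=z$, differentiating in $z$, and setting $z=0$. Each $p_i$ is multi-affine, has nonnegative coefficients, and is stable or zero. A monomial of $p_0$ survives all $n$ steps exactly when $I=J$, so

$$
p_n=\sum_S|\det B_{S,S}|^2.
$$

Define

$$
\operatorname{cap}(p_i)=\inf\frac{p_i}{\prod_{j>i}x_j^{1-\alpha_j}y_j^{\alpha_j}},
$$

with the infimum over positive values of the remaining variables. We claim that

$$
\operatorname{cap}(p_{i-1})\le e^{h(\alpha_i)}\operatorname{cap}(p_i). \tag{S.1}
$$

Fix positive values of the variables with index above $i$, and write $p_{i-1}=a+bx+cy+dxy$, so that $p_i=b+c$. We have $ad\le bc$. Otherwise the Möbius map $x\mapsto-(a+bx)/(c+dx)$ would preserve the upper half-plane, contradicting stability. With $\alpha=\alpha_i$, it suffices to prove

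$$
\inf_{x,y>0}\frac{a+bx+cy+dxy}{x^{1-\alpha}y^\alpha}\le e^{h(\alpha)}(b+c). \tag{S.2}
$$

For $\alpha=0$, let $y\to0$ and then $x\to\infty$. The case $\alpha=1$ is symmetric.

For $0<\alpha<1$, we may assume $a,b,c>0$, by increasing them slightly while keeping $ad\le bc$ and passing to the limit. The numerator is at most $(a+bx)(a+cy)/a$. The choice

$$
x=\frac{a(1-\alpha)}{\alpha b},\qquad y=\frac{a\alpha}{(1-\alpha)c}
$$

bounds the infimum by $e^{2h(\alpha)}b^{1-\alpha}c^\alpha$. The weighted arithmetic–geometric mean inequality gives $e^{h(\alpha)}b^{1-\alpha}c^\alpha\le b+c$. This proves (S.2), and hence (S.1).

Finally, $p_0$ is at least each of its terms. Take logarithms and average with respect to $\mu$. Since $\mu$ is balanced, the average exponents of $x_i$ and $y_i$ are $1-\alpha_i$ and $\alpha_i$. Therefore

$$
\log\operatorname{cap}(p_0)\ge\sum\mu(I,J)\log|\det B_{I,J}|^2.
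$$

Combining this with (S.1) for $i=1,\dots,n$ completes the proof. ∎

### S.3 Proof of Theorem 3.1

For $s=(I,J)$ with $|I|=|J|$, write $|s|=|I|$ and $G_s=G_{I,J}$. Jacobi's identity gives

$$
|\det G_s|=\frac{|\det M_{J^c,I^c}|}{|\det M|}. \tag{S.3}
$$

Both determinants on the right are multi-affine in at most $\Delta n$ regular variables. Let $\mathcal S$ be the set of pairs for which the numerator is not the zero polynomial. It contains the empty pair, and the other pairs contribute nothing to (2.2). For $s\in\mathcal S$, put $m_s=\mathbb E\log|\det G_s|$, which is finite by Lemma S.2.

*Step 1: balanced averages of the means.* Let $\mu$ be balanced and supported on $\mathcal S$, and put $\theta=e^{-\ell/4}$. Apply Lemma 3.1 to $B=\theta G$. We have

$$
h(\alpha)\le\frac\ell2\alpha+\log(1+e^{-\ell/2}),\qquad\sum_i\alpha_i=\sum_s\mu(s)|s|.
$$

Taking expectations therefore gives

$$
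2\sum_s\mu(s)\Big(m_s-\frac{\ell|s|}2\Big)\le\mathbb E\log\sum_S\theta^{2|S|}|\det G_{S,S}|^2+ne^{-\ell/2}.
$$

The $\ell^2$ norm of a sequence is at most its $\ell^r$ quasi-norm. By Jensen's inequality and Lemma S.3, the expectation on the right is at most

$$
\frac2r\log\sum_S(C_0\theta^r)^{|S|}\le\frac2r\,nC_0\theta^r.
$$

Consequently,

$$
\sum_s\mu(s)\Big(m_s-\frac{\ell|s|}2\Big)\le\kappa:=\frac{2C_0}{r}\,ne^{-r\ell/4}. \tag{S.4}
$$

*Step 2: choice of the gauge.* For $\varphi\in\mathbb R^n$, write $\varphi(I)=\sum_{i\in I}\varphi_i$. Linear programming duality gives

$$
\min_\varphi\max_{s\in\mathcal S}\Big\{m_s-\frac{\ell|s|}2+\varphi(I)-\varphi(J)\Big\}=\max_{\mu\text{ balanced}}\sum_s\mu(s)\Big(m_s-\frac{\ell|s|}2\Big).
$$

Both extrema are attained, since the point mass at the empty pair is balanced. By (S.4), there is a deterministic $\varphi$ with

$$
m_s+\varphi(I)-\varphi(J)\le\kappa+\frac{\ell|s|}2\qquad\text{for all }s\in\mathcal S. \tag{S.5}
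$$

Under Assumption 2, $m_s$ is constant on each orbit of the group. The uniform measure on the orbit of $s$ is balanced, because all its marginals equal $|s|/n$. Applying (S.4) to this measure shows that (S.5) holds with $\varphi=0$.

In either case, set $D=\mathrm{diag}(e^{\varphi_i})$.

*Step 3: fluctuations.* Write $\Phi=\Phi_\varepsilon(DMD^{-1})$. By (2.2),

$$
e^{2\Phi}=\sum_{s\in\mathcal S}e^{2Z_s},\qquad Z_s=\log|\det G_s|+\varphi(I)-\varphi(J)-\ell|s|.
$$

Let $0<\lambda\le r/4=\beta/16$. By (S.3), Cauchy–Schwarz and Lemma S.2(ii),

$$
\mathbb E\exp\{\lambda(\log|\det G_s|-m_s)\}\le\exp(4C_1\Delta n\lambda^2).
$$

Since $\lambda\le2$, we have $e^{\lambda\Phi}\le\sum_se^{\lambda Z_s}$. Moreover,

$$
\sum_se^{-\lambda\ell|s|/2}\le\sum_{I,J}e^{-\lambda\ell(|I|+|J|)/4}=(1+e^{-\lambda\ell/4})^{2n}.
$$

Together with (S.5), these bounds give

$$
\frac1\lambda\log\mathbb Ee^{\lambda\Phi}\le\kappa+4C_1\Delta n\lambda+\frac{2n}\lambda e^{-\lambda\ell/4}. \tag{S.6}
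$$

Choose $\lambda=\min\{\beta/16,\ 8(\log\ell)/\ell\}$. If the second value is the minimum, the last term of (S.6) equals $n/(4\ell\log\ell)$. Otherwise $(\log\ell)/\ell\ge\beta/128$, and the right side of (S.6) is at most $Cn$. In both cases the right side is at most $Cn(\log\ell)/\ell$.

Jensen's inequality now gives (3.1). Markov's inequality and $\lambda\ge(\beta/16)(\log\ell)/\ell$ give (3.2). ∎

### S.4 Proofs of Corollary 3.1 and Theorem 3.2

Each singular value below $\varepsilon$ contributes at least $\ell/2$ to $\Phi_{\sqrt\varepsilon}$. Hence $N_A(\varepsilon)\le2\Phi_{\sqrt\varepsilon}(A)/\ell$, and (3.1) at level $\sqrt\varepsilon$ gives the first bound in (3.3).

For the second, use

$$
\sum_{j\le k}\log\frac1{\sigma_j(A)}\le k\ell+\Phi_\varepsilon(A),\qquad\ell=3\sqrt{(n/k)\log(en/k)}.
$$

For this choice, $\log\ell\le C\log(en/k)$. This proves Corollary 3.1.

For Theorem 3.2(i), a regular bipartite graph has a perfect matching. Label the columns of the hopping block so that this matching is its diagonal. Assumption 1 then holds, and the automorphisms give Assumption 2. Corollary 3.1 applies.

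For part (ii), work on a torus of even side at least 4. Choose a direction $e$ with a regular law, and match each even site $x$ to $x+e$. Translations by even vectors preserve the law and act transitively on each side. Corollary 3.1 gives the bound uniformly in the side length. It passes to $\nu$ on open intervals by the portmanteau theorem, and then to closed intervals because the bound is continuous in $\varepsilon$. ∎

### S.5 Proof of Theorem 4.1

The sequence $\mathbb EL_k(DP_TD^{-1})$ is subadditive in $T$, and its growth rate is $\Lambda_k$ for every fixed $D$. This gives the lower bound. The exponents $\gamma_j=\Lambda_j-\Lambda_{j-1}$ are finite and nonincreasing in $j$.

By Cauchy–Binet, every minor of $P_T$ is multi-affine in the $nT$ multipliers. We discard minors that vanish identically and put $m_{I,J}=\mathbb E\log|\det(P_T)_{I,J}|$ for the others.

For any family of at most $4^n$ such minors $p_s$ and any constants $c_s$, Lemma S.2(ii) with $\lambda=r/(2\sqrt T)$ gives

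$$
\mathbb E\max_s(\log|p_s|+c_s)\le\max_s(\mathbb E\log|p_s|+c_s)+\frac{n\log4}\lambda+C_1nT\lambda. \tag{S.7}
$$

The last two terms sum to at most $Cn\sqrt T$.

*Step 1: principal minors.* We claim that

$$
m_{S,S}\le T\Lambda_{|S|}+2C_1n. \tag{S.8}
$$

Split $P_{qT}$ into $q$ consecutive blocks $Q^{(a)}U^{(a)}$, where $U^{(a)}=V_{(a-1)T+1}$. Then

$$
\det(P_{qT})_{S,S}=\sum_{\substack{S_0,\dots,S_q\\S_0=S_q=S}}\ \prod_{a=1}^q\det Q^{(a)}_{S_a,S_{a-1}}\prod_{i\in S_{a-1}}U^{(a)}_{ii}.
$$

Condition on the $Q^{(a)}$ and view this as a polynomial in the $qn$ entries of the $U^{(a)}$. Different chains of sets give different monomials. The constant chain has coefficient $\prod_a\det Q^{(a)}_{S,S}$. Lemma S.2(i) therefore gives

$$
\mathbb EL_{|S|}(P_{qT})\ge q\,\mathbb E\log|\det Q^{(1)}_{S,S}|-C_1qn\ge q(m_{S,S}-2C_1n).
$$

Divide by $q$ and let $q\to\infty$ to obtain (S.8).

*Step 2: balanced averages.* Let $\mu$ be balanced and supported on nonvanishing minors of size $k$. Apply Lemma 3.1 to $e^{-T\gamma_k}P_T$, using $h\le\log2$. Then (S.7) and (S.8) give

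$$
\begin{aligned}
\sum\mu(I,J)m_{I,J}-kT\gamma_k&\le\mathbb E\max_S\{\log|\det(P_T)_{S,S}|-|S|T\gamma_k\}+n\log2\\
&\le T\max_{0\le j\le n}(\Lambda_j-j\gamma_k)+Cn\sqrt T.
\end{aligned}
$$

The last maximum is attained at $j=k$. Hence every such balanced average is at most $T\Lambda_k+Cn\sqrt T$.

*Step 3: conclusion.* Duality, as in Section S.3, supplies $\varphi$ such that

$$
m_{I,J}+\varphi(I)-\varphi(J)\le T\Lambda_k+Cn\sqrt T
$$

for all nonvanishing minors of size $k$. If no balanced measure exists, the minimax value is $-\infty$, and the same conclusion holds. Under the symmetry hypothesis, the orbit measures show that $\varphi=0$ works.

Take $D=\mathrm{diag}(e^{\varphi_i})$. For any $A$, the number $e^{L_k(A)}$ is the operator norm of the matrix of its $k\times k$ minors. It is therefore at most $2^n$ times the largest modulus of such a minor. One more application of (S.7) gives

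$$
\mathbb EL_k(DP_TD^{-1})\le T\Lambda_k+Cn\sqrt T.\qquad∎
$$

### S.6 Proof of Proposition 5.1

Let $w=\lceil\ell^2\rceil$, so that $2w+1\le3\ell^2\le n$. The cycle contains at least $n/(6\ell^2)$ disjoint blocks of $2w+1$ consecutive sites.

Label one block $0,\dots,2w$, and put $S_j=g_1+\dots+g_j$, with $S_0=0$. Define $u_j=e^{S_{j-1}}$ for $1\le j\le2w$, and $u_j=0$ elsewhere. The only nonzero entries of $Mu$ are

$$
(Mu)_0=-1,\qquad(Mu)_{2w}=e^{S_{2w}}.
$$

The event $\{S_w\ge2\sqrt w,\ S_{2w}\le0\}$ has a positive probability that does not depend on $w$. On this event, $\|Mu\|\le\sqrt2\,e^{-2\ell}\|u\|$.

Vectors from different blocks have disjoint supports, and so do their images. By the min–max principle, the expected number of singular values at most $\sqrt2\,e^{-2\ell}$ is at least $cn/\ell^2$. Each of them is below $\varepsilon$ and contributes at least $\ell/2$ to $\Phi_\varepsilon(M)$. This proves both bounds for $D=\mathrm{Id}$.

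By (2.2), $\mathbb E\Phi_\varepsilon(DMD^{-1})$ is convex in $\varphi=(\log D_{ii})_i$. It is also invariant under cyclic shifts of $\varphi$ and under the addition of a constant. Averaging over shifts shows that its minimum is attained at $\varphi=0$. ∎
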